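\documentclass{amsart}
\usepackage{amssymb}

\title[Galois action on spaces of knots]
{Galois action on spaces of knots: \\ The kernel in dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R32, 55P48; Secondary 14F35, 57K16, 57R40}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\con}{\mathsf{con}}
\newcommand{\Fin}{\mathsf{Fin}}
\newcommand{\Bx}{\mathsf{Box}}
\newcommand{\Pre}{\mathrm{Pre}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Map}{\mathrm{Map}}
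\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}
\maketitle

\begin{abstract}
The absolute Galois group of $\Q$ acts on the $p$-completion of the little $n$-disks operad, and through it on the $p$-completed space of long knots in $\R^n$. For $n=2$ the action on the operad is far from abelian. We determine its kernel for every $n\geqslant 4$ and every prime $p$: it is exactly the kernel of the cyclotomic character. Hence the Galois action on all homotopy and homology groups of these knot spaces is cyclotomic, torsion included. For the Goodwillie--Weiss tower of classical knots we reach the same conclusion on homotopy groups when $p$ is regular, and modulo torsion for all $p$.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

By Bely\u\i's theorem \cite{Be}, the absolute Galois group $G_\Q$ acts faithfully on profinite braids. Furusho \cite{F1} extended this action to profinite knots and asked whether it remains faithful. In \cite{F2} he treated the linear version, which goes back to Kassel and Turaev \cite{KT}. He proved that the unipotent part of the Grothendieck--Teichm\"uller group acts trivially on proalgebraic knots. The proof rests on a twisting argument of Drinfeld \cite{Dr} and Le--Murakami \cite{LM}. That argument works in characteristic $0$ and gives no information on torsion.

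Boavida de Brito and Horel \cite{BH1,BH2} constructed an action which retains the torsion and exists in every dimension. The pro-$p$ Grothendieck--Teichm\"uller group $GT_p$ acts on the $p$-completion $E_n^\wedge$ of the little $n$-disks operad. Through embedding calculus it then acts on the $p$-completed Goodwillie--Weiss tower of the space $\Emb_c(\R,\R^n)$ of long knots. In this paper we study the Bely\u\i-type question for this action.

For $n=2$ the group $GT_p$ is the whole group of homotopy automorphisms of $E_2^\wedge$, and $G_\Q$ acts faithfully on the full profinite completion of $E_2$ \cite{H1,H2}. Our main result is that only the cyclotomic character $\chi:G_\Q\to\Z_p^\times$ survives from dimension four on.

\medskip
{\bf Theorem A (Theorem \ref{operad theorem}).}
{\it Let $n\geqslant 4$ and let $p$ be any prime.

(1) The image of $GT_p$ in $\pi_0\Aut(E_n^\wedge)$ is abelian.

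(2) An element $\sigma\in G_\Q$ acts on $E_n^\wedge$ by a map homotopic to the identity if and only if $\chi(\sigma)=1$.}

\medskip
{\bf Theorem B (Theorem \ref{knot theorem}).}
{\it Let $n\geqslant 4$. Every $\sigma\in G_\Q$ with $\chi(\sigma)=1$ acts on the $p$-completion of $\Emb_c(\R,\R^n)$, and on its Goodwillie--Weiss tower, by a map homotopic to the identity. For long knots modulo immersions, no other element does.}

\medskip
Theorem B is an integral counterpart of \cite[Theorem A(2)]{F2}, in higher dimensions and for the whole space of knots. It has no restriction on the degree or on the prime. In contrast, \cite{BH2} identifies the action on the layers of the tower in a range of degrees that depends on $p$. Over $\Q$ the automorphisms of $E_n$ are described by graph complexes \cite{FTW}; we make no use of these. For classical knots our result is weaker.

\medskip
{\bf Theorem C (Theorem \ref{classical theorem}).}
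{\it Let $V=\pi_i\bigl(T_k\Emb_c(\R,\R^3)\bigr)\otimes\Z_p$ with $i\geqslant0$ and $2\leqslant k<\infty$. Complex conjugation is central in the image of $G_\Q$ in $\Aut V$. The action on $V$ factors through $\chi$ if $p$ is regular. The action on $V\otimes\Q$ factors through $\chi$ for every $p$.}

\medskip
The mechanism behind Theorem A also applies to algebraic varieties.

\medskip
{\bf Theorem D (Theorem \ref{variety theorem}).}
{\it Let $d\geqslant 2$. The action of $G_\Q$ on the $p$-completed \'etale homotopy type of the ordered configuration space of $\mathbb A^d$ factors, up to homotopy, through $\Gal(\Q^{\rm ab}/\Q)$. The same holds for any rational hyperplane arrangement tensored with $\mathbb A^d$.}

\medskip
The idea of the proof of Theorem A is short. Two orthogonal planes in $\R^n$ give two commuting actions of $GT_p$. A rotation exchanges the planes, so the two actions agree up to homotopy. This is the argument of Eckmann--Hilton, in the form used in Whitehead's lemma that $K_1$ is abelian. What makes it available is the product formula for configuration categories of Boavida de Brito and Weiss \cite{BW}, which we extend to three factors. That Galois symmetry becomes abelian for stable objects such as $BU$ was observed by Sullivan \cite{Su}.

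Two things are not proved here. We do not determine the kernel for $n=3$ at irregular primes (Problem \ref{irregular problem}). And our theorems concern the action of \cite{BH1,BH2}; its comparison with the actions of \cite{F1,KT} is raised as a question in \cite{BH2}, and we do not address it.

In \S\ref{review} we recall the constructions and state the results that we quote. In \S\ref{threefold} we treat threefold box products. The four theorems are proved in \S\ref{main}.

\medskip
{\bf Convention.}
We fix a prime $p$ and an embedding $\overline\Q\subset\mathbb C$, and write $c\in G_\Q$ for complex conjugation. The prime $p$ is {\it regular} if it does not divide the class number of $\Q(\mu_p)$; this includes $p=2$. We work in $\infty$-categories, so limits, colimits and mapping spaces are derived. $\Aut$ of an object denotes its space of self-equivalences.

\section{Configuration categories and the Galois action}\label{review}
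This section is expository.

\subsection{Box products}
Let $\mathcal S$ be the $\infty$-category of spaces. Let $\mathcal P$ be that of pro-objects in truncated spaces with finitely many components whose homotopy groups are finite $p$-groups. It has all small limits and colimits. A map in $\mathcal P$ is an equivalence exactly when it induces an isomorphism on $H^*(-;\F_p)$. The completion functor $\mathcal S\to\mathcal P$, $X\mapsto X^\wedge$, preserves colimits and finite products \cite[\S2]{BH1}.

\begin{nota}
(1) Let $\Fin$ be the category of the sets $\underline k=\{1,\dots,k\}$, $k\geqslant0$. For $\mathcal C=\mathcal S$ or $\mathcal P$, a {\it $\Fin$-object} of $\mathcal C$ is a contravariant functor to $\mathcal C$ from the category of simplices of the nerve $N\Fin$. For $\mathcal C=\mathcal S$ this is the same as a simplicial space over $N\Fin$.

(2) The {\it configuration category} $\con(M)$ of a manifold $M$ is a $\Fin$-object of $\mathcal S$. Its objects are the injections $\underline k\to M$. Its morphisms are the paths of configurations in which points may merge but never separate. The homeomorphism group of $M$ acts continuously on $\con(M)$.

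(3) An object of the category $\Bx_r$ is a set $\underline k$ with $r$ equivalence relations whose intersection is equality. A morphism is a map preserving each relation. The functor $p_0:\Bx_r\to\Fin$ forgets the relations. For $1\leqslant i\leqslant r$, the functor $p_i:\Bx_r\to\Fin$ takes the quotient by the $i$-th relation, with the classes numbered in the order of their least elements.
\end{nota}

A simplicial space over $N\Fin$ is {\it conservative} if it is local with respect to all the maps
\begin{equation}\label{generators}
\Delta[\ell]\xrightarrow{\ u\ }\Delta[k]\longrightarrow N\Fin,
\qquad u:[\ell]\to[k]\ \text{a monotone surjection}.
\end{equation}
The localization functor $\Lambda$ onto conservative objects has an explicit formula \cite[\S2]{BW}. For a simplex $\alpha$ of $N\Fin$, the value $(\Lambda W)(\alpha)$ is a colimit of values of $W$, along a diagram that depends only on $\alpha$. The same formula defines $\Lambda$ and the natural map $W\to\Lambda W$ for $\Fin$-objects of $\mathcal P$. We call a map a {\it $\Lambda$-equivalence} if $\Lambda$ inverts it.

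\begin{defn}
For $\Fin$-objects $X_1,\dots,X_r$ of $\mathcal C$, put
$$
\Pre(X_1,\dots,X_r)(\alpha):=\coprod_{p_0\beta=\alpha}\ \prod_{i=1}^r X_i(p_i\beta),
$$
where $\beta$ runs over the finitely many simplices of $N\Bx_r$ above $\alpha$. Their {\it box product} is
$$
\boxtimes(X_1,\dots,X_r):=\Lambda\,\Pre(X_1,\dots,X_r).
$$
For $r=2$ we write $X_1\boxtimes X_2$.
\end{defn}

Only finite products and colimits occur in this definition. So for $\Fin$-objects of $\mathcal S$ there is a natural equivalence
\begin{equation}\label{completion}
\boxtimes(X_1,\dots,X_r)^\wedge\simeq\boxtimes(X_1^\wedge,\dots,X_r^\wedge).
\end{equation}

Taking products of configurations, and of paths, gives a map
\begin{equation}\label{product map}
\Pre\bigl(\con(M_1),\dots,\con(M_r)\bigr)\longrightarrow\con(M_1\times\dots\times M_r).
\end{equation}
Strictly speaking it is defined on the equivalent subobject where the $r$ Moore paths have equal length. It commutes with homeomorphisms of the factors and with permutations of the factors.

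\begin{thm}[{\cite[\S2]{BW}}]\label{additivity}
Configuration categories are conservative. For $r=2$ the map \eqref{product map} is a $\Lambda$-equivalence.
\end{thm}

\subsection{The $GT_p$-action}
The group $GT_p$ of \cite{Dr} acts on the pro-$p$ completion of the operad of parenthesized braids. Hence it acts on $E_2^\wedge$ and on
$$A:=\con(\R^2)^\wedge .$$
There is a homomorphism $G_\Q\to GT_p$, and $\chi$ extends to $GT_p$. The element $c$ maps to the pair $(-1,1)$, which fixes the associator and sends each braid to its mirror image. So $c$ acts on $A$ as the reflection of $\R^2$ in the real axis.

By Theorem \ref{additivity} and \eqref{completion} we have $\con(\R^n)^\wedge\simeq A\boxtimes\con(\R^{n-2})^\wedge$. The action of \cite{BH1} is the action on the first factor. It defines a homomorphism
$$
\rho_n:GT_p\longrightarrow\pi_0\Aut\bigl(\con(\R^n)^\wedge\bigr)\cong\pi_0\Aut(E_n^\wedge),
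$$
where the identification of the two groups is also from \cite{BH1}. The induced action on $H_{n-1}(E_n(2);\Z_p)\cong\Z_p$ is $\chi$ \cite[Theorem E]{BH1}.

\subsection{Long knots}\label{long knots}
Let $n\geqslant3$. The facts in this subsection are in \cite[\S\S2--4]{BH2}. Taking the limits of the pro-spaces in $E_n^\wedge$ gives an $\infty$-operad in spaces $L_pE_n$, the aritywise $p$-completion of $E_n$. The group $GT_p$ acts on it under $E_1$.

For $2\leqslant k\leqslant\infty$, let $X_k$ be the space of operad maps $E_1\to L_pE_n$ truncated at arity $k$. It is based at the standard map. Put
$$
\mathcal K_{n,k}:=\Omega^2\,\mathrm{fib}(X_k\to X_2),\qquad
\overline{\mathcal K}_{n,k}:=\Omega^2X_k .
$$
These spaces depend functorially on $L_pE_n$ as an operad under $E_1$. This defines the action of $GT_p$ on them. They have the following properties.

\begin{enumerate}
\item[(K1)] For finite $k$ we have $\pi_i\mathcal K_{n,k}\cong\pi_i\bigl(T_k\Emb_c(\R,\R^n)\bigr)\otimes\Z_p$, and this is a finitely generated $\Z_p$-module. For $n\geqslant4$ the tower converges, and $\mathcal K_{n,\infty}$ is the $p$-completion of $\Emb_c(\R,\R^n)$. The spaces $\overline{\mathcal K}_{n,k}$ play the same role for long knots modulo immersions.
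\item[(K2)] $X_2\simeq L_pE_n(2)\simeq L_pS^{n-1}$. Linear embeddings $\R\to\R^n$ give a map $S^{n-1}\to X_\infty$ whose composite with $X_\infty\to X_2$ is the completion map.
\item[(K3)] For $s\geqslant3$ the fibre of $X_s\to X_{s-1}$ is $\Omega^{s-2}Z_s$, where $Z_s$ is $(s-1)(n-2)$-connected. The group $\pi_tZ_s$ is a $GT_p$-submodule of $\pi_tE_n(s)\otimes\Z_p$.
\end{enumerate}

\subsection{The Galois group}\label{Galois group}
Let $\Omega_p$ be the maximal pro-$p$ extension of $\Q(\mu_p)$ unramified outside $p$ and $\infty$. Put
$$\mathcal G:=\Gal(\Omega_p/\Q),\qquad N:=\ker(\chi:\mathcal G\to\Z_p^\times).$$
The map $G_\Q\to GT_p$ factors through $\mathcal G$ \cite{Ih}. The group $\mathcal G$ is topologically finitely generated \cite[Chapter X]{NSW}. We use two further results.

\begin{thm}[Nikolov--Segal \cite{NS}]\label{Nikolov-Segal}
Let $H$ be a topologically finitely generated profinite group. The subgroup generated algebraically by the commutators of $H$ is closed. Every homomorphism from $H$ to a profinite group is continuous.
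\end{thm}

\begin{thm}[Soul\'e \cite{So}]\label{Soule}
For $p$ odd and $j>0$ even, $H^1(\Z[1/p],\Q_p(j))=0$.
\end{thm}

\section{Threefold box products}\label{threefold}
To compare the actions on two planes, we need a product that is symmetric in them. We also need to know that it recovers the action of \cite{BH1}.

\begin{lem}\label{pre preserves}
Let $X$ be a $\Fin$-object of $\mathcal S$. Then $\Pre(X,-)$ preserves $\Lambda$-equivalences between $\Fin$-objects of $\mathcal S$.
\end{lem}

\begin{proof}
The simplicial space $\Pre(X,Y)$ is the pullback of $X\times Y$ along $N\Bx_2\to N\Fin\times N\Fin$. Colimits of simplicial spaces are stable under base change, so $\Pre(X,-)$ preserves colimits. It therefore suffices to treat the generating maps $u$ of \eqref{generators}.

Put $W=\Pre(X,\Delta[k])$. Then $\Pre(X,u)$ is the projection $W\times_{\Delta[k]}\Delta[\ell]\to W$. Writing $W$ as a colimit of simplices reduces us to the projection
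$$
q:P:=\Delta[m]\times_{\Delta[k]}\Delta[\ell]\longrightarrow\Delta[m].
$$
Here $\theta:[m]\to[k]$ is any monotone map, and $\Delta[m]$ has an arbitrary map to $N\Fin$.

We first note that $Y\times\Delta[1]\to Y$ is a $\Lambda$-equivalence for every $Y$ over $N\Fin$. By passing to colimits we may take $Y=\Delta[a]$. The prism $\Delta[a]\times\Delta[1]$ is the colimit of a zigzag
$$\Delta[a+1]\leftarrow\Delta[a]\to\Delta[a+1]\leftarrow\dots\to\Delta[a+1].$$
Every term maps onto $\Delta[a]$ by a monotone surjection, which is a $\Lambda$-equivalence. The indexing category is contractible, so the claim follows. Consequently, simplicially homotopic maps over $N\Fin$ become homotopic after applying $\Lambda$.

Now $P$ is the nerve of the poset $\{(i,j):\theta(i)=u(j)\}$. The map
$$s(i)=\bigl(i,\min u^{-1}(\theta(i))\bigr)$$
is a monotone section of $q$, and $sq\leqslant\mathrm{id}$. This inequality gives a simplicial homotopy from $sq$ to the identity over $\Delta[m]$. Hence $q$ is a $\Lambda$-equivalence.
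\end{proof}

\begin{prop}\label{three factors}
Let $M_1,M_2,M_3$ be manifolds and put $X_i=\con(M_i)^\wedge$.

(1) The map \eqref{product map} induces an equivalence
$$\kappa:\boxtimes(X_1,X_2,X_3)\xrightarrow{\ \sim\ }\con(M_1\times M_2\times M_3)^\wedge .$$

(2) Transport the action of $\Aut(X_1)$ on the first variable along $\kappa$. The result agrees with the action obtained from $X_1\boxtimes\con(M_2\times M_3)^\wedge$.
\end{prop}

\begin{proof}
Let $R_1,R_2,R_3$ be equivalence relations on $\underline k$ with trivial intersection. They determine the pair $(R_1,R_2\cap R_3)$ on $\underline k$, and the pair induced by $R_2,R_3$ on $\underline k/(R_2\cap R_3)$. Conversely these two pairs determine the triple. This correspondence respects morphisms and the numbering by least elements. So it is an isomorphism $\Bx_3\cong\Bx_2\times_{\Fin}\Bx_2$, the fibre product being taken along $p_2$ and $p_0$.

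We obtain maps
\begin{equation}\label{nesting}
\Pre(X,Y,Z)\longrightarrow\Pre\bigl(X,\Pre(Y,Z)\bigr)\longrightarrow\Pre(X,Y\boxtimes Z),
\end{equation}
natural in $\Fin$-objects $X,Y,Z$ of $\mathcal S$ or of $\mathcal P$. In $\mathcal S$ the first map is an equivalence, and the second is a $\Lambda$-equivalence by Lemma \ref{pre preserves}.

Take $X,Y,Z$ to be $\con(M_1),\con(M_2),\con(M_3)$. The threefold map \eqref{product map} is then the composite of \eqref{nesting} with the maps induced by two twofold ones. By Theorem \ref{additivity} it is a $\Lambda$-equivalence. Completing and using \eqref{completion} gives (1).

In $\mathcal P$, the maps \eqref{nesting} give
$$\boxtimes(X_1,X_2,X_3)\longrightarrow X_1\boxtimes(X_2\boxtimes X_3)\simeq X_1\boxtimes\con(M_2\times M_3)^\wedge .$$
This map is natural in $X_1$, so it is $\Aut(X_1)$-equivariant. It is the completion of an equivalence compatible with $\kappa$. This proves (2).
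\end{proof}

The next lemma plays the role that the Twistor Lemma plays in \cite{F2}.

\begin{lem}[Exchange Lemma]\label{exchange}
Let $n\geqslant4$ and $C=\con(\R^{n-4})^\wedge$. For $\sigma\in\Aut(A)$, the automorphisms $\boxtimes(\sigma,1,1)$ and $\boxtimes(1,\sigma,1)$ of $\boxtimes(A,A,C)$ are homotopic.
\end{lem}

\begin{proof}
Exchanging the first two relations is an automorphism of $\Bx_3$ over $\Fin$. It gives an equivalence $\tau:\boxtimes(X,Y,Z)\to\boxtimes(Y,X,Z)$, natural in all three variables. Naturality gives
\begin{equation}\label{tau}
\tau\circ\boxtimes(\sigma,1,1)\simeq\boxtimes(1,\sigma,1)\circ\tau
\end{equation}
as self-maps of $\boxtimes(A,A,C)$.

The map \eqref{product map} commutes with permutations of the factors. Therefore $\kappa\tau\kappa^{-1}$ is the completion of $\con(w)$, where
$$w:\R^2\times\R^2\times\R^{n-4}\to\R^2\times\R^2\times\R^{n-4},\qquad w(x,y,z)=(y,x,z).$$
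Since $w$ lies in $SO(n)$, a path in $SO(n)$ gives a homotopy from $\con(w)$ to the identity. So $\tau$ is homotopic to the identity, and \eqref{tau} proves the lemma.
\end{proof}

\section{Main results}\label{main}

\subsection{The little disks operads}

\begin{lem}\label{commutators}
Every element of $N$ is a finite product of commutators in $\mathcal G$.
\end{lem}

\begin{proof}
By the Kronecker--Weber theorem, the maximal abelian extension of $\Q$ unramified outside $p$ and $\infty$ is $\Q(\mu_{p^\infty})$. This field lies in $\Omega_p$. So $N$ is the closure of the commutator subgroup of $\mathcal G$. That subgroup is already closed by Theorem \ref{Nikolov-Segal}.
\end{proof}

\begin{thm}\label{operad theorem}
Let $n\geqslant4$.

(1) The image of $\rho_n:GT_p\to\pi_0\Aut(E_n^\wedge)$ is abelian.

(2) The kernel of $G_\Q\to\pi_0\Aut(E_n^\wedge)$ is $\Gal(\overline\Q/\Q(\mu_{p^\infty}))$.
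\end{thm}

\begin{proof}
(1) By Proposition \ref{three factors}, $\rho_n(\sigma)$ corresponds under $\kappa$ to $\boxtimes(\sigma,1,1)$. For $\sigma,\sigma'\in GT_p$, the Exchange Lemma gives
\begin{align*}
\boxtimes(\sigma,1,1)\circ\boxtimes(\sigma',1,1)
&\simeq\boxtimes(\sigma,1,1)\circ\boxtimes(1,\sigma',1)\\
&\simeq\boxtimes(1,\sigma',1)\circ\boxtimes(\sigma,1,1)\\
&\simeq\boxtimes(\sigma',1,1)\circ\boxtimes(\sigma,1,1).
\end{align*}
The middle homotopy is the functoriality of $\boxtimes$ in its separate variables.

(2) By (1) and Lemma \ref{commutators}, $N$ acts trivially. Conversely, an element that acts trivially on $E_n^\wedge$ acts trivially on $H_{n-1}(E_n(2);\Z_p)$, so it lies in $\ker\chi$.
\end{proof}

\begin{cor}
For $n\geqslant 4$ there is a unique homomorphism
$$\psi:\Z_p^\times\to\pi_0\Aut(E_n^\wedge)$$
such that $\rho_n(\sigma)=\psi(\chi(\sigma))$ for all $\sigma\in G_\Q$. The map $\psi(\lambda)$ has degree $\lambda$ on $E_n(2)$. An element of $G_\Q$ acts trivially at all primes $p$ if and only if it fixes $\Q^{\rm ab}$.
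\end{cor}

\begin{proof}
This follows from Theorem \ref{operad theorem} and the surjectivity of $\chi$. The last assertion also uses that $\Q^{\rm ab}$ is the compositum of the fields $\Q(\mu_{p^\infty})$.
\end{proof}

\subsection{Long knots}
The homotopy in the Exchange Lemma rotates the planes, and for $n=4$ it moves the line $\R\subset\R^n$. The knot spaces are loop spaces based at this line. The next lemma shows that this causes no difficulty.

\begin{lem}\label{based}
Let $n\geqslant3$. The forgetful homomorphism
$$\pi_0\Aut_{E_1/}(L_pE_n)\to\pi_0\Aut(L_pE_n)$$
is injective.
\end{lem}

\begin{proof}
Restriction to $E_1$ gives a fibre sequence
$$\Aut_{E_1/}(L_pE_n)\to\Aut(L_pE_n)\to X_\infty .$$
So it suffices to show that $\pi_1X_\infty=0$.

By (K3), the fibre of $X_s\to X_{s-1}$ is $\bigl((s-1)(n-3)+1\bigr)$-connected for $s\geqslant3$. In particular it is simply connected. The space $X_2$ is simply connected by (K2). Hence all the $X_s$ are simply connected, and all the maps $\pi_2X_s\to\pi_2X_{s-1}$ are surjective. Milnor's exact sequence now gives $\pi_1X_\infty=0$.
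\end{proof}

\begin{thm}\label{knot theorem}
Let $n\geqslant4$.

(1) The commutator subgroup of $GT_p$ acts on the towers $\{\mathcal K_{n,k}\}$ and $\{\overline{\mathcal K}_{n,k}\}$, $2\leqslant k\leqslant\infty$, by maps homotopic to the identity. So does every $\sigma\in G_\Q$ with $\chi(\sigma)=1$.

(2) If $\sigma\in G_\Q$ acts trivially on $\pi_{n-3}\overline{\mathcal K}_{n,k}$ for some $k$, then $\chi(\sigma)=1$.
\end{thm}

\begin{proof}
(1) By Theorem \ref{operad theorem}, such an element is trivial in $\pi_0\Aut(L_pE_n)$. By Lemma \ref{based}, it is homotopic to the identity under $E_1$. Both towers are functors of the operad under $E_1$.

(2) We have $\pi_{n-3}\overline{\mathcal K}_{n,k}=\pi_{n-1}X_k$. By (K2), the image of the equivariant map $\pi_{n-1}X_k\to\pi_{n-1}X_2=\Z_p$ contains $1$. The action on the target is $\chi$.
\end{proof}

\begin{rem}
In particular, for $n\geqslant 4$ the Galois modules $\pi_i\Emb_c(\R,\R^n)\otimes\Z_p$ and $H^i(\Emb_c(\R,\R^n);\Z/p^r)$ are modules over $\Z_p^\times$, for all $i$ and $r$. So the Soul\'e characters, which are visible on braids, never occur as extension classes in them. Neither do the classes attached to irregular primes.
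\end{rem}

\subsection{Classical knots}
In $\R^3$ there is room for only one plane. The remaining line still carries a reflection, and this is enough to move complex conjugation off the plane.

\begin{lem}\label{central}
The image of $c$ commutes with the image of $GT_p$ in $\pi_0\Aut_{E_1/}(L_pE_3)$.
\end{lem}

\begin{proof}
By Lemma \ref{based} it suffices to work in $\pi_0\Aut(\con(\R^3)^\wedge)$. Write $\con(\R^3)^\wedge\simeq A\boxtimes\con(\R)^\wedge$. The element $c$ acts as $\mathrm{diag}(1,-1,1)$. This matrix is joined to $\mathrm{diag}(1,1,-1)$ by a path in $O(3)$. The latter acts through the second variable of the box product. It therefore commutes with $GT_p$, which acts through the first.
\end{proof}

\begin{lem}\label{regular}
Let $p$ be regular. Let $\varphi$ be a continuous homomorphism from $\mathcal G$ to a profinite group such that $\varphi(c)$ is central in $\varphi(\mathcal G)$. Then $\varphi$ factors through $\chi$.
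\end{lem}

\begin{proof}
Replacing $\varphi$ by $(\varphi,\chi)$, we may assume that $\chi$ factors through $H:=\varphi(\mathcal G)$. We must show that $\chi:H\to\Z_p^\times$ is injective.

Suppose that $p=2$. Then $H/\langle\varphi(c)\rangle$ is the Galois group of a totally real pro-$2$ extension of $\Q$ unramified outside $2$. The only quadratic field of this kind is $\Q(\sqrt2)$, so this group is procyclic. Being a central extension of a procyclic group, $H$ is abelian. Now apply Lemma \ref{commutators}.

Suppose that $p$ is odd. Put $K=\Q(\mu_p)$ and $P=\Gal(\Omega_p/K)$, and let $U$ be the group of $p$-units of $K$. Since $p$ is regular, Kummer theory gives an equivariant isomorphism
$$\Hom(P,\mu_p)\cong U/U^p .$$
The element $c$ acts on $\mu_p$ by inversion. So the $c$-invariant part of $\Hom(P,\F_p)$ corresponds to the $(-1)$-eigenspace of $U/U^p$.

Both $U$ and its subgroup of real elements have rank $(p-1)/2$. Hence $c$ acts trivially on $U$ modulo torsion. The $(-1)$-eigenspace is therefore the image of $\mu_p$, and has dimension $1$.

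By hypothesis $c$ acts trivially on $\varphi(P)$. It follows that $\Hom(\varphi(P),\F_p)$ has dimension at most $1$, so the pro-$p$ group $\varphi(P)$ is procyclic. It maps onto $1+p\Z_p\cong\Z_p$ under $\chi$, and this map must then be an isomorphism. Since $N\subset P$, we get $\varphi(N)=1$.
\end{proof}

\begin{thm}\label{classical theorem}
Let $V=\pi_i\mathcal K_{3,k}$ with $i\geqslant0$ and $2\leqslant k<\infty$.

(1) The representation $G_\Q\to\Aut V$ is continuous, and $c$ is central in its image.

(2) If $p$ is regular, it factors through $\chi$.

(3) For every $p$, the representation on $V\otimes\Q$ factors through $\chi$.
\end{thm}

\begin{proof}
(1) By (K1), $V$ is a finitely generated $\Z_p$-module. Its additive automorphisms are $\Z_p$-linear and form a profinite group. The action factors through $\mathcal G$, so it is continuous by Theorem \ref{Nikolov-Segal}. Centrality is Lemma \ref{central}.

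(2) This follows from (1) and Lemma \ref{regular}.

(3) By (2) we may assume that $p$ is odd. The space $E_3(s)$ is an iterated fibration, with sections, whose fibres are wedges of $2$-spheres. So its rational homotopy groups are generated by $\pi_2$ under Whitehead products. The action on $\pi_2\otimes\Z_p=H_2(E_3(s);\Z_p)$ is $\chi$ \cite[Proposition 2.4]{BH2}. Hence the action on $\pi_tE_3(s)\otimes\Q_p$ is $\chi^{t-1}$.

Let $F^s\subset V\otimes\Q$ be the kernel of the map to $\pi_i\mathcal K_{3,s-1}\otimes\Q$ for $3\leqslant s\leqslant k+1$, and put $F^s=0$ for larger $s$. Then $F^3=V\otimes\Q$. By (K3), $\mathrm{gr}^s:=F^s/F^{s+1}$ is a subquotient of $\pi_{i+s}E_3(s)\otimes\Q_p$. So $\mathcal G$ acts on it by $\chi^{i+s-1}$, and $N$ acts on it trivially.

Suppose that $N$ acts non-trivially on $V\otimes\Q$. Let $j\geqslant1$ be maximal such that $(g-1)F^s\subset F^{s+j}$ for all $g\in N$ and all $s$. Then $g\mapsto g-1$ defines a non-zero continuous homomorphism
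$$N\longrightarrow\bigoplus_s\Hom(\mathrm{gr}^s,\mathrm{gr}^{s+j})\cong\Q_p(j)^{\oplus r},$$
equivariant for conjugation by $\mathcal G$. Since $c$ is central in the image of $\mathcal G$, the integer $j$ is even.

The groups $H^*(\Z_p^\times,\Q_p(j))$ vanish because $j\neq0$. Inflation and restriction therefore give
$$0\neq\Hom_{\mathcal G}(N,\Q_p(j))\cong H^1(\mathcal G,\Q_p(j))\subset H^1(\Z[1/p],\Q_p(j)).$$
This contradicts Theorem \ref{Soule}.
\end{proof}

So a non-cyclotomic action on these groups can occur only at an irregular prime, and only through torsion. The argument does not exclude it there. Indeed, by the reflection theorem $\Omega_p$ then contains CM fields that are not abelian over $\Q$.

\begin{prob}\label{irregular problem}
Let $p$ be irregular. Does $G_\Q$ act on $E_3^\wedge$, or at least on the groups $\pi_0\mathcal K_{3,k}$, through the cyclotomic character?
\end{prob}

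\subsection{Configuration varieties}
For a scheme $Y$, let $\Pi Y\in\mathcal P$ be its $p$-completed \'etale homotopy type \cite{AM}. Thus $H^*(\Pi Y;\F_p)=H^*_{\text{\'et}}(Y;\F_p)$. If $Y$ is a variety over $\Q$, we write $\overline\Pi Y=\Pi(Y_{\overline\Q})$. It carries an action of $G_\Q$, natural in $Y$.

Let $\mathcal A$ be a finite set of non-zero linear forms on $\Q^k$. Put
$$
M_d=\bigl\{(x_1,\dots,x_d)\in(\mathbb A^k)^d\ :\ (\ell(x_1),\dots,\ell(x_d))\neq0\ \text{ for all }\ell\in\mathcal A\bigr\}.
$$
When $\mathcal A$ consists of the differences of the coordinates, $M_d$ is the space of ordered configurations of $k$ points in $\mathbb A^d$.

\begin{thm}\label{variety theorem}
For $d\geqslant2$, the homomorphism $G_\Q\to\pi_0\Aut(\overline\Pi M_d)$ factors through $\Gal(\Q^{\rm ab}/\Q)$.
\end{thm}

\begin{proof}
For $S\subset\mathcal A$, let $U(S)\subset\mathbb A^k$ be the locus where no form of $S$ vanishes. Let $I$ be the poset of tuples $(S_1,\dots,S_d)$ with union $\mathcal A$, ordered by reverse inclusion. The open sets $U(S_1)\times\dots\times U(S_d)$ cover $M_d$. Consider the maps
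$$
\operatorname*{colim}_I\prod_{a=1}^d\overline\Pi\,U(S_a)\ \longleftarrow\
\operatorname*{colim}_I\overline\Pi\Bigl(\prod_{a=1}^dU(S_a)\Bigr)\ \longrightarrow\ \overline\Pi M_d .
$$

The left map is an equivalence by the K\"unneth formula. For a given point of $M_d$, the tuples whose open set contains it form a poset with a least element: take $S_a$ to be the set of forms that do not vanish at $x_a$. This poset is contractible. So the right map is an equivalence by descent for \'etale cohomology. Both maps are equivariant for $G_\Q$ and for permutations of the $d$ factors.

The group $G_\Q^{\,d}$ acts on the left term, and its diagonal gives the Galois action. Let $\sigma_a\in\pi_0\Aut(\overline\Pi M_d)$ be the class of $\sigma$ acting on the $a$-th factor. Then $\sigma_a$ and $\sigma'_b$ commute for $a\neq b$.

The permutations of the factors belong to $GL_d$, which acts on $M_d$. The group $GL_d(\mathbb C)$ is connected, and $\overline\Pi M_d\simeq M_d(\mathbb C)^\wedge$ naturally by the comparison theorem \cite{AM}. So the permutations are homotopic to the identity. As they conjugate the $\sigma_a$ into one another, we get $\sigma_1=\dots=\sigma_d$. Hence all the classes $\sigma_a$ commute with one another, and the image of $G_\Q$ is abelian.

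It remains to show that the kernel is closed. Write $X=\overline\Pi M_d$ as a cofiltered limit of truncated spaces $Y_j$ with finitely many components and finite $p$-groups as homotopy groups. The cohomology of $X$ is finite, so each $\Map(X,Y_j)$ has finitely many components and finite homotopy groups. Therefore
$$\pi_0\Map(X,X)=\varprojlim_j\pi_0\Map(X,Y_j).$$
We also have $X\simeq\varprojlim_L\Pi(M_{d,L})$, where $L$ runs over the number fields in $\overline\Q$. So each projection $X\to Y_j$ factors through some $\Pi(M_{d,L})$, and its class has an open stabilizer in $G_\Q$. The kernel is the intersection of these stabilizers, and so it is closed.
\end{proof}

\begin{rem}
The hypothesis $d\geqslant2$ is needed. The configuration space of three points in $\mathbb A^1$ is $\mathbb A^1\times\mathbb G_m\times(\mathbb P^1\setminus\{0,1,\infty\})$. The outer Galois action on its pro-$p$ fundamental group has non-abelian image \cite{Ih}.
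\end{rem}

\begin{thebibliography}{FTW}

\bibitem[AM]{AM} M.~Artin and B.~Mazur, {\it Etale homotopy}, Lecture Notes in Math. {\bf 100}, Springer, 1969.

\bibitem[Be]{Be} G.~V.~Bely\u\i, {\it On Galois extensions of a maximal cyclotomic field}, Math. USSR Izv. {\bf 14} (1980), 247--256.

\bibitem[BH1]{BH1} P.~Boavida de Brito and G.~Horel, {\it On the formality of the little disks operad in positive characteristic}, J. Lond. Math. Soc. (2) {\bf 104} (2021), 634--667.

\bibitem[BH2]{BH2} P.~Boavida de Brito and G.~Horel, {\it Galois symmetries of knot spaces}, Compos. Math. {\bf 157} (2021), 997--1021.

\bibitem[BW]{BW} P.~Boavida de Brito and M.~S.~Weiss, {\it The configuration category of a product}, Proc. Amer. Math. Soc. {\bf 146} (2018), 4497--4512.

\bibitem[Dr]{Dr} V.~G.~Drinfeld, {\it On quasitriangular quasi-Hopf algebras and on a group that is closely connected with $\Gal(\overline\Q/\Q)$}, Leningrad Math. J. {\bf 2} (1991), 829--860.

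\bibitem[FTW]{FTW} B.~Fresse, V.~Turchin and T.~Willwacher, {\it The rational homotopy of mapping spaces of $E_n$ operads}, arXiv:1703.06123.

\bibitem[F1]{F1} H.~Furusho, {\it Galois action on knots I: Action of the absolute Galois group}, arXiv:1211.5469.

\bibitem[F2]{F2} H.~Furusho, {\it Galois action on knots II: Proalgebraic string links and knots}, arXiv:1405.4575.

\bibitem[H1]{H1} G.~Horel, {\it Profinite completion of operads and the Grothendieck--Teichm\"uller group}, Adv. Math. {\bf 321} (2017), 326--390.

\bibitem[H2]{H2} G.~Horel, {\it Automorphisms of the little disks operad with torsion coefficients}, arXiv:1612.03420.

\bibitem[Ih]{Ih} Y.~Ihara, {\it Profinite braid groups, Galois representations and complex multiplications}, Ann. of Math. (2) {\bf 123} (1986), 43--106.

\bibitem[KT]{KT} C.~Kassel and V.~Turaev, {\it Chord diagram invariants of tangles and graphs}, Duke Math. J. {\bf 92} (1998), 497--552.

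\bibitem[LM]{LM} T.~T.~Q.~Le and J.~Murakami, {\it The universal Vassiliev--Kontsevich invariant for framed oriented links}, Compositio Math. {\bf 102} (1996), 41--64.

\bibitem[NSW]{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, {\it Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[NS]{NS} N.~Nikolov and D.~Segal, {\it On finitely generated profinite groups, I: strong completeness and uniform bounds}, Ann. of Math. (2) {\bf 165} (2007), 171--238.

\bibitem[So]{So} C.~Soul\'e, {\it On higher $p$-adic regulators}, in Algebraic $K$-theory, Evanston 1980, Lecture Notes in Math. {\bf 854}, Springer, 1981, 372--401.

\bibitem[Su]{Su} D.~Sullivan, {\it Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. (2) {\bf 100} (1974), 1--79.

\end{thebibliography}

\end{document}
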